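\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\def\Rm{\mathrm{Rm}}
\def\Ric{\mathrm{Ric}}
\def\R{\mathrm{R}}
\def\cW{\mathcal{W}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp Weyl gap and cylindrical singularities]
{A sharp Weyl gap for shrinking Ricci solitons and cylindrical singularities of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C25, 53E20; Secondary 53C24.}
\keywords{shrinking Ricci soliton, Weyl tensor, gap theorem, invariant cone, Sobolev inequality, rigidity}

\begin{abstract}
We classify the complete gradient shrinking Ricci solitons of dimension $n\ge200$ that satisfy $(n-1)(n-2)|W|^2\le2\R^2$. They are flat, or finite quotients of round cylinders or of $S^{n/2}\times S^{n/2}$. The constant is optimal for even $n$. We deduce an integral gap theorem involving only the Weyl tensor. We also show that, in these dimensions, the Ricci flow of a closed locally conformally flat manifold with positive scalar curvature has only locally cylindrical or flat tangent flows.
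\end{abstract}
\maketitle

\section{Introduction}

In this paper we determine, in high dimensions, how much Weyl curvature a shrinking Ricci soliton must have if it is not a round cylinder. We then apply the answer to singularities of the Ricci flow. A \emph{shrinker} $(M,g,f)$ is a connected $n$-dimensional Riemannian manifold with a smooth function $f$ such that
\begin{equation}\label{sol}
\Ric+\mathrm{Hess}\,f=\tfrac12g.
\end{equation}
When $M$ is complete, we normalize $f$ and define the entropy $\mu$ by
\[
\R+|\nabla f|^2=f,\qquad(4\pi)^{-\frac n2}\int_Me^{-f}dv=e^\mu,
\]
where $\R$ is the scalar curvature. A complete shrinker has finite fundamental group \cite{Wy}, and $\R>0$ unless it is the flat $\mathbb R^n$ \cite{Ch,PRS}. Li and Wang \cite{LW} proved that it satisfies the Sobolev inequality
\begin{equation}\label{sob}
\Big(\int_M|\varphi|^{\frac{2n}{n-2}}dv\Big)^{\frac{n-2}n}\le C(n)e^{-\frac{2\mu}n}\int_M\big(4|\nabla\varphi|^2+\R\varphi^2\big)dv
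\end{equation}
for all compactly supported Lipschitz functions $\varphi$.

Let $W$ be the Weyl tensor, with $|W|^2=W_{ijkl}W_{ijkl}$. Complete shrinkers with $n\ge4$ and $W=0$ are finite quotients of $\mathbb R^n$, $S^n$ or $S^{n-1}\times\mathbb R$; see \cite{NW,PW,Zh,MS}. Gap theorems replace the vanishing of $W$ by its smallness. Catino proved a pointwise gap theorem for shrinkers with nonnegative Ricci curvature \cite{Ca1}, and an integral one for compact shrinkers \cite{Ca2}. Wu \cite{Wu} used \eqref{sob} to obtain an integral gap theorem for compact shrinkers with $4\le n\le8$. Both integral theorems also restrict the traceless Ricci tensor. For recent results in dimension four and for Einstein manifolds, see \cite{CW} and \cite{BCDM}.

A related problem is to find open curvature conditions, preserved by the Ricci flow, under which the singularities can be identified. Huisken's pinching condition \cite{Hu} leads to round spheres. Positive isotropic curvature also allows the neck $S^{n-1}\times\mathbb R$ \cite{Ha2,Br}. Neither condition allows $S^k\times\mathbb R^{n-k}$ with $k\le n-2$.

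\vspace{.1in}
\emph{Throughout the paper we set $\kappa=\sqrt{(n-1)(n-2)/2}$.}
\vspace{.1in}

Our main result assumes nothing about the Ricci tensor and needs no curvature bound.

\begin{theorem}\label{main}
Let $(M,g,f)$ be a complete shrinker of dimension $n\ge200$. If
\begin{equation}\label{cone}
\kappa|W|\le\R
\end{equation}
everywhere, then $(M,g)$ is isometric to $\mathbb R^n$, to a finite quotient of $S^k\times\mathbb R^{n-k}$ with $\frac n2\le k\le n$, or to a finite quotient of $S^{n/2}\times S^{n/2}$.
\end{theorem}

\begin{remark}
All these spaces satisfy \eqref{cone}. On $S^k\times\mathbb R^{n-k}$ one has
\begin{equation}\label{cyl}
\frac{\kappa^2|W|^2}{\R^2}=\frac{(n-k)(n-k-1)}{k(k-1)},
\end{equation}
and $S^{n/2}\times S^{n/2}$ gives equality in \eqref{cone}. So for even $n$, \eqref{cone} is exactly the threshold at which a non-cylindrical shrinker first appears. For $n=2m+1$, the space $S^m\times S^{m+1}$ shows that the constant is optimal up to a factor $1+O(n^{-3})$.
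\end{remark}

Combining Theorem \ref{main} with \eqref{sob} gives a high-dimensional counterpart of the gap theorem in \cite{Wu}. It has no Ricci term and no volume term, and $M$ need not be compact.

\begin{theorem}\label{intgap}
Let $(M,g,f)$ be a complete shrinker of dimension $n\ge200$. If
\[
\Big(\int_M|W|^{\frac n2}dv\Big)^{\frac2n}<\frac{e^{2\mu/n}}{4\kappa\,C(n)},
\]
then $(M,g)$ is isometric to $\mathbb R^n$ or to a finite quotient of $S^n$ or $S^{n-1}\times\mathbb R$.
\end{theorem}

The exact constant matters because it makes \eqref{cone} invariant under the Ricci flow. This leads to the next result.

\begin{theorem}\label{flow}
Let $g(t)$, $t\in[0,T)$, be a maximal Ricci flow on a closed manifold of dimension $n\ge200$, with $\kappa|W|<\R$ at $t=0$.
\begin{itemize}
\item[(I)] There are constants $\epsilon,C>0$ such that $\kappa|W|\le(1-\epsilon)\R$ and $|\Rm|\le C\R$ for all $t$.
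\item[(II)] If the flow is of Type I, then every blow-up limit at a singular point is a finite quotient of $S^k\times\mathbb R^{n-k}$ with $k>\frac n2$.
\item[(III)] In general, the regular part of every tangent flow at time $T$, in the sense of Bamler \cite{Ba}, is flat or locally isometric to $S^k\times\mathbb R^{n-k}$ with $k>\frac n2$.
\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{flow} applies to every locally conformally flat metric of positive scalar curvature. Each $k>n/2$ already occurs for such metrics: take the product of the unit sphere $S^k$ with a closed manifold of curvature $-1$, a circle or a point. We do not rule out singular flat cones in (III).
\end{remark}

The proofs rest on two algebraic facts. For an algebraic curvature tensor $T$, put
\[
Q(T)_{ijkl}=\tfrac12T_{ijpq}T_{klpq}+T_{ipkq}T_{jplq}-T_{iplq}T_{jpkq},\qquad P(T)=\langle Q(T),T\rangle.
\]
The first fact bounds the cubic term in the Bochner formula for $|W|^2$. In \cite{Ca2,Wu} this term is bounded by $\frac52|W|^3$ when $n\ge7$, whereas $\kappa/n<1/\sqrt2$.

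\begin{theorem}\label{cubic}
If $n\ge88$, every algebraic Weyl tensor on $\mathbb R^n$ satisfies
\[
P(W)\le\frac\kappa n|W|^3.
\]
If equality holds and $W\ne0$, then $n$ is even and $W$ is, up to a rotation, a positive multiple of the Weyl tensor of $S^{n/2}\times S^{n/2}$.
\end{theorem}

\begin{remark}
This inequality is a conjecture of B\"ohm and Wilking for $n\ge12$, and the cone \eqref{cone} is also due to them. To our knowledge, they announced the inequality and the invariance of the cone for sufficiently large $n$; see \cite{Wi,Po}. We know of no published proof, so we give one. We do not reach the conjectured range $n\ge12$, and the numbers $88$ and $200$ come only from our estimates.
\end{remark}

The second fact is a new monotone quantity. It supplies the control of the Ricci tensor that \eqref{cone} lacks.

\begin{theorem}\label{mono}
Let $n\ge200$. On the open cone $\kappa|W|<\R$, the ratio
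\[
\frac{|\Ric|^2}{\R^2-\kappa^2|W|^2}
\]
is nonincreasing along Hamilton's ODE $\frac d{dt}\Rm=Q(\Rm)$.
\end{theorem}

The strategy is as follows.
\begin{itemize}
\item[(1)] A maximizer of $P$ gives an operator on $3$-tensors with an eigenvalue of high multiplicity. We bound this multiplicity by a trace, in the spirit of the Rozenblum--Cwikel--Lieb inequality. This proves Theorem \ref{cubic}.
\item[(2)] The derivative in Theorem \ref{mono} vanishes at every cylinder in the cone. An exact identity reduces its sign to a second-order estimate for $P$ near these cylinders.
\item[(3)] We integrate over the shrinker, as Huisken did with $|A|/H$ for self-shrinkers \cite{Hu2}, and as Ni and Wallach did with $|\Ric|/\R$ \cite{NW}.
\end{itemize}

Section \ref{sec2} fixes notation and proves the trace formulas. Sections \ref{sec3} and \ref{sec4} prove Theorems \ref{cubic} and \ref{mono}. Section \ref{sec5} contains the gap theorems, and Section \ref{sec6} treats the Ricci flow.

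\section{Decomposition and trace formulas}\label{sec2}

Our sign convention makes $T_{ijij}$ a sectional curvature. For symmetric matrices $h,h'$ we write $T(h)_{ik}=T_{ijkl}h_{jl}$ and $T(h,h')=\langle T(h),h'\rangle$. Let $h\wedge h'$ be half the Kulkarni--Nomizu product, so that $\langle T,h\wedge h'\rangle=2T(h,h')$. We denote the Weyl part of $T$ by $T_W$, and the traceless Ricci tensor by $E$.

The following facts are standard \cite{Ha,Hu,BW}. The gradient of $P$ is $3Q$, and $Q$ maps Weyl tensors to Weyl tensors. If a dot denotes the derivative along Hamilton's ODE, then
\begin{equation}\label{ode}
\dot\R=|\Ric|^2,\qquad\dot\Ric=\Rm(\Ric),\qquad\dot W=Q(W)+\tfrac1{n-2}(E\wedge E)_W.
\end{equation}
On a shrinker, with $\Delta_f=\Delta-\nabla_{\nabla f}$, we have
\begin{equation}\label{pde}
\Delta_f\Rm=\Rm-2Q(\Rm).
\end{equation}

For a traceless symmetric matrix $h$ with $|h|=1$, put $U_h=(h\wedge h)_W$. In an eigenbasis of $h$, its only nonzero components are the sectional ones,
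\begin{equation}\label{Uh}
(U_h)_{ijij}=h_ih_j+\frac{h_i^2+h_j^2}{n-2}-\frac1{(n-1)(n-2)}\qquad(i\ne j).
\end{equation}
Its norm is given by
\begin{equation}\label{normU}
|U_h|^2=\frac{(n-2)^2}{\kappa^2}\Big(1-\Lambda\big(\tr h^4-\tfrac1n\big)\Big),\qquad\Lambda:=\frac{n(n-1)}{(n-2)^2}.
\end{equation}
Thus $|U_h|\le(n-2)/\kappa$, with equality only if $h^2=g/n$. In that case $U_h$ is a positive multiple of the Weyl tensor of $S^{n/2}\times S^{n/2}$.

\vspace{.1in}

In the rest of this section, $W$ is a Weyl tensor with $|W|=2$ on an $r$-dimensional space $V$. Define a symmetric operator $\cW$ on $V\otimes V$ by $\cW_{ik,jl}=W_{ijkl}$, and let $J$ exchange the two factors. Write $\cW=S+A$, where $S$ acts on symmetric tensors and $A$ on skew tensors. By the Bianchi identity,
\begin{equation}\label{rule}
W_{ipjq}=S_{ij,pq}+A_{ij,pq},\qquad W_{ijpq}=2A_{ij,pq}.
\end{equation}
So $A$ is the usual curvature operator, $|A|^2=1$ and $|S|^2=3$.

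Put $X=S^2$ and $Y=A^2$, and define
\[
(\Phi_X)_{ik,jl}=X_{ij,kl},\qquad(\Phi_Y)_{ik,jl}=Y_{ij,kl},\qquad\rho_{ik}=\tfrac14W_{ijpq}W_{kjpq}.
\]
Then $\tr\rho=1$. Let $\tr_2$ be the trace over the second factor. We have $\tr_2S=\tr_2A=0$, $\tr_2X=3\rho$ and $\tr_2Y=\rho$. We shall use the invariants
\begin{gather*}
s=\tr S^3,\quad a=\tr A^3,\quad x=\tr S^4,\quad y=\tr A^4,\quad\delta=|\rho|^2,\\
x'=\tr X\Phi_X,\qquad y'=\tr Y\Phi_Y,\qquad z=\tr X\Phi_Y=\tr Y\Phi_X.
\end{gather*}
From \eqref{rule} we get
\begin{equation}\label{cross}
\tr\cW\Phi_X=0,\quad\tr\cW J\Phi_X=-s,\quad\tr\cW\Phi_Y=2a,\quad\tr\cW J\Phi_Y=a.
\end{equation}
The operator on $V\otimes V$ attached to $Q(W)$ is
\begin{equation}\label{Qop}
\cW^2+2\Phi_Y+(\Phi_Y-\Phi_X)J.
\end{equation}
In particular, $P(W)=2s+6a$.

Let $\cH\subset V^{\otimes3}$ consist of the tensors that are skew in the first two indices and have zero cyclic sum. For an operator $F$ on $V\otimes V$ commuting with $J$, put $L_F=F_{12}+F_{13}+F_{23}$. This operator commutes with all permutations of the factors, so it preserves $\cH$. Let $L=L_{\cW}$.

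\begin{lemma}\label{traces}
The traces of the powers of $L$ on $\cH$ are
\begin{align*}
\tr_\cH L^2&=4(r-1),\\
\tr_\cH L^3&=(r-3)s+(r-7)a,\\
\tr_\cH L^4&=(r-4)x+(r+4)y+56\delta-5x'-2z-13y'.
\end{align*}
\end{lemma}

\begin{proof}
Let $c$ be a cyclic permutation of the three factors, and let $\Pi=2-c-c^2$. Then $\Pi/3$ is the projection onto two copies of $\cH$. Hence $\tr_\cH O=\frac16\tr(O\Pi)$ for every $O$ commuting with permutations. Expanding the product gives
\begin{equation}\label{t1}
\begin{aligned}
\tr_\cH L_FL_G={}&r\tr FG-2\tr FGJ\\
&+2\langle\tr_2F,\tr_2G\rangle-\langle\tr_2FJ,\tr_2GJ\rangle
\end{aligned}
\end{equation}
for $F,G\in\{\cW,\cW^2\}$. With $F=G=\cW$, this is the first formula.

Next write $L^2=L_{\cW^2}+T$, where $T$ is the sum of the six conjugates of $B=\cW_{12}\cW_{23}$ by permutations. In components,
\[
B_{i_1i_2i_3}^{j_1j_2j_3}=-W_{i_1j_1i_2m}W_{i_3j_3j_2m}.
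\]
We have $\tr_\cH L_FT=\tr(L_FB\Pi)$. In each term of this trace, either a factor $W$ is contracted with itself and the term vanishes, or the two factors $W$ share two indices and \eqref{rule} applies. The contributions are
\begin{align*}
F_{12}:&\quad-\tr FJ\cW^2,\\
F_{13}:&\quad-8\tr F\Phi_Y+2\tr FJ\Phi_Y,\\
F_{23}:&\quad2\tr FJ\Phi_Y-\tr F(\Phi_X-\Phi_Y).
\end{align*}
Taking $F=\cW$ and using \eqref{cross}, and then taking $F=\cW^2$, we obtain
\begin{equation}\label{t2}
\tr_\cH LT=-s-9a,\qquad\tr_\cH L_{\cW^2}T=-x+y-x'-4z-11y'.
\end{equation}
By \eqref{t1}, $\tr_\cH LL_{\cW^2}=(r-2)s+(r+2)a$. The second formula follows.

It remains to compute $\tr_\cH T^2=\langle B,T\Pi\rangle$. For permutations $\pi,\tau$ put
\[
[\pi,\tau]=\sum B_{i_1i_2i_3}^{j_1j_2j_3}\,B_{i_{\pi(1)}i_{\pi(2)}i_{\pi(3)}}^{j_{\tau(1)}j_{\tau(2)}j_{\tau(3)}}.
\]
Then $\tr_\cH T^2$ is the sum of $[\pi,\tau]$ over pairs of equal sign, with weight $2$ if $\pi=\tau$ and weight $-1$ otherwise. In each such term the four factors $W$ form two pairs, and the factors in a pair share at least two indices. So \eqref{rule} applies again. For example, $[321,321]=16Y_{im,jl}Y_{jm,il}=16y'$. With rows $\pi$ and columns $\tau$, the values are
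\[
\begin{array}{c|ccc}
&123&231&312\\\hline
123&16\delta&2(y'-z)&2(y'-z)\\
231&2(y'-z)&4(y'+z)&4y'\\
312&2(y'-z)&4y'&4(y'+z)
\end{array}
\]
and
\[
\begin{array}{c|ccc}
&213&132&321\\\hline
213&-4(y'+z)&4\delta&x'-y'\\
132&x'+y'+2z&-4(y'+z)&4y'\\
321&4y'&x'-y'&16y'
\end{array}
\]
Hence $\tr_\cH T^2=28\delta-3x'+6z+9y'$. By \eqref{t1},
\[
\tr_\cH L_{\cW^2}^2=(r-2)x+(r+2)y+28\delta.
\]
Together with \eqref{t2}, this proves the third formula.
\end{proof}

As an illustration, the Weyl tensor of $\mathbb{CP}^2$ has $s=3a$, $x=3y=\frac32$, $\delta=\frac14$ and $x'=y'=z=0$. The three traces are $12$, $0$ and $18$. This agrees with the nonzero eigenvalues $\pm\sqrt{3/2}$ of $L$ on $\cH$, each of multiplicity four.

We also need two upper bounds for $\delta$.

\begin{lemma}\label{delta}
We have $4\delta\le1+y$. If $S\le\sigma$ for some $\sigma>0$, then also
\[
\delta\le\frac1{2r}+\frac{\sigma(r+3)}{36}(3\sigma-s).
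\]
\end{lemma}

\begin{proof}
Let $\omega_i$ be an orthonormal eigenbasis of $A$ in the skew matrices, with eigenvalues $\alpha_i$. Then $\rho=-\sum\alpha_i^2\omega_i^2$. The squared norm of the exterior product of $\omega_i$ and $\omega_j$ is a positive multiple of $1+\delta_{ij}-4\tr\omega_i^2\omega_j^2$. Multiplying by $\alpha_i^2\alpha_j^2$ and summing gives $1+y-4\delta\ge0$.

For a symmetric matrix $q$, let $F=q\otimes1+1\otimes q$ act on symmetric tensors. Then
\begin{gather*}
\tr SF=0,\qquad\tr S^2F=6\langle\rho,q\rangle,\qquad\tr SF^2=-\langle Sq,q\rangle,\\
\tr F^2=(r+2)|q|^2+(\tr q)^2.
\end{gather*}
Therefore
\begin{align*}
0&\le\tr\,(S+F)(\sigma-S)(S+F)\\
&\le3\sigma-s-12\langle\rho,q\rangle+\sigma\big((r+3)|q|^2+(\tr q)^2\big).
\end{align*}
The matrix $q_0=\rho-\frac1{2r}g$ satisfies $\langle\rho,q_0\rangle=\delta-\frac1{2r}$ and
\[
(r+3)|q_0|^2+(\tr q_0)^2\le(r+3)\big(\delta-\tfrac1{2r}\big).
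\]
Choosing $q=\frac6{\sigma(r+3)}q_0$ finishes the proof.
\end{proof}

\section{Cubic inequality for Weyl tensor}\label{sec3}

\begin{proof}[Proof of Theorem \ref{cubic}]
Let $W$ maximize $P$ among Weyl tensors on $\mathbb R^n$ with $|W|=2$. Then $Q(W)=pW$, where $p=P(W)/4$. Suppose that $p\ge2\kappa/n$. Since $n\ge88$, this gives $p>1.39$. We shall show that $p=2\kappa/n$ and that $W$ has the stated form.

By \eqref{Qop}, on symmetric and on skew tensors respectively,
\begin{equation}\label{crit}
pS=X+3\Phi_Y-\Phi_X,\qquad pA=Y+\Phi_Y+\Phi_X.
\end{equation}
We fix $\sigma=0.925$.

\vspace{.1in}
\emph{Step 1: eigenvalues of $S$.} Let $Sh=\lambda h$ with $\lambda\ne0$ and $|h|=1$. Then $h$ is traceless, and we work in its eigenbasis. By \eqref{crit},
\begin{equation}\label{eig}
\lambda(p-\lambda)=\sum_{i,j}h_ih_j\,(3Y_{ij,ij}-X_{ij,ij}).
\end{equation}
Both this sum and $|A|^2=1$ split according to the indices of the components of $W$. Let $\theta\le1$ be the sum of the four largest numbers $h_i^2$. There are three kinds of components.
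\begin{itemize}
\item $K_{ij}=W_{ijij}$ contributes $K_{ij}^2$ to $|A|^2$ and $-(h_i-h_j)^2K_{ij}^2$ to \eqref{eig}.
\item $W_{ijik}$, with $i,j,k$ distinct, contributes $2W_{ijik}^2$ to $|A|^2$. Its contribution to \eqref{eig} is this number times $-(h_i-h_j)(h_i-h_k)$. That factor lies in $[-2,\theta]$.
\item Take four distinct indices, say $1,2,3,4$, and put
\begin{align*}
u&=(W_{1234},\ W_{1342},\ W_{1423}),\\
m&=(h_1h_2+h_3h_4,\ h_1h_3+h_2h_4,\ h_1h_4+h_2h_3).
\end{align*}
The two contributions are $2|u|^2$ and $2\sum m_i(3u_i^2-|u|^2)$. Since $\sum u_i=0$, the numbers $3u_i^2-|u|^2$ have sum zero and square sum $\frac32|u|^4$. So the ratio of the second contribution to the first is, in absolute value, at most
\[
\Big(\tfrac12\sum_{i<j}(m_i-m_j)^2\Big)^{1/2}\le\max|m_i-m_j|\le\theta.
\]
\end{itemize}
It follows that
\begin{equation}\label{window}
-2\le\lambda(p-\lambda)\le\theta-\sum_{i<j}\big(\theta+(h_i-h_j)^2\big)K_{ij}^2.
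\end{equation}
The left inequality gives $\lambda>-\sigma$.

Suppose that $\lambda>\sigma$. Since $W$ is traceless,
\[
\lambda=\tfrac12\langle W,U_h\rangle=-\sum_{i<j}(h_i-h_j)^2K_{ij}.
\]
Recall that $U_h$ has only sectional components, and note that $\sum_{i<j}(h_i-h_j)^2=n$. The Cauchy--Schwarz inequality gives $\lambda\le|U_h|$ and
\[
\sum_{i<j}K_{ij}^2\ge\frac{\lambda^2}{|U_h|^2},\qquad\sum_{i<j}(h_i-h_j)^2K_{ij}^2\ge\frac{\lambda^2}n.
\]
So \eqref{window} implies
\[
p\le G(\lambda):=\frac{n-1}n\lambda+\frac\theta\lambda-\frac{\theta\lambda}{|U_h|^2}.
\]
We have $|U_h|^2\le|h\wedge h|^2=2-2\tr h^4\le2-\theta^2/2$. Hence
\[
\sigma G(\sigma)\le\sigma^2+\theta-\frac{\theta\sigma^2}{2-\theta^2/2}\le1+\frac{\sigma^2}3<1.39\,\sigma.
\]
The middle inequality holds because the expression before it increases in $\theta\in[0,1]$, as $\sigma^2<0.9$. Thus $G(\sigma)<p$. At the other end of the interval $[\sigma,|U_h|]$,
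\[
G(|U_h|)=\frac{n-1}n|U_h|\le\frac{2\kappa}n\le p.
\]
Since $G$ is convex, we must have $\lambda=|U_h|=(n-2)/\kappa$ and $p=2\kappa/n$. Then $h^2=g/n$ and $W$ is a positive multiple of $U_h$, as required.

It remains to exclude the case in which all eigenvalues of $S$ lie in $[-\sigma,\sigma]$. In that case
\begin{equation}\label{xb}
x\le3\sigma^2<2.567,\qquad0\le3\sigma-s\le3a,
\end{equation}
where we used $s=2p-3a$ and $2p>3\sigma$.

\vspace{.1in}
\emph{Step 2: eigenvalues of $A$.} Let $A\omega=\alpha\omega$, where $\omega$ is a skew matrix with $|\omega|=1$. Hamilton's formula $Q=A^2+A^\#$ \cite{Ha} gives
\[
\alpha(p-\alpha)=-\tr(\mathrm{ad}_\omega A\,\mathrm{ad}_\omega A).
\]
On skew matrices, $\mathrm{ad}_\omega$ has operator norm at most $1$ and annihilates $\omega$. So $|\alpha(p-\alpha)|\le1-\alpha^2$, which implies $-0.45\le\alpha\le0.72$. Summing $\alpha^2(0.72-\alpha)(\alpha+0.45)\ge0$ over the eigenvalues, we get
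\begin{equation}\label{yb}
y\le0.324+0.27a.
\end{equation}

\vspace{.1in}
\emph{Step 3: counting eigenvalues.} Let $V$ be the orthogonal complement of $\{v:W(\cdot,\cdot,\cdot,v)=0\}$, and let $r=\dim V$. We regard $W$ as a Weyl tensor on $V$. In dimension four one has $P(W)\le\frac{\sqrt6}4|W|^3$ \cite{Hu,Ca2}, that is, $p\le\sqrt{3/2}$. So $r\ge5$.

The definition of $Q$ says that $L\,W(\cdot,\cdot,\cdot,v)=Q(W)(\cdot,\cdot,\cdot,v)$. Thus $p$ is an eigenvalue of $L$ on $\cH$ with multiplicity at least $r$. For every $b>0$, therefore,
\[
rp^2(p+b)^2\le\tr_\cH L^2(L+b)^2.
\]
Pairing \eqref{crit} with $X$ and with $Y$ gives $ps=x-x'+3z$ and $pa=y+y'+z$. Also $x+2x'\ge0$, because it is three times the squared norm of the full symmetrization of $X$. Hence
\[
-5x'-2z-13y'\le\tfrac{11}3ps-3x-13pa+13y.
\]
Lemma \ref{traces} and $s=2p-3a$ now give
\begin{equation}\label{count}
\begin{aligned}
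56\delta\ge{}&rp^2(p+b)^2-\tfrac{22}3p^2+24pa-(r-7)x-(r+17)y\\
&-4b\big((r-3)p-(r-1)a\big)-4b^2(r-1).
\end{aligned}
\end{equation}
Since $a\ge0$, the right side increases in $p$ for $p\ge1.39$. So we may replace $p$ by $1.39$ in it. On the other hand, Lemma \ref{delta}, \eqref{xb} and \eqref{yb} give
\begin{equation}\label{up}
56\delta\le\frac{28}r+4.32(r+3)a,\qquad56\delta\le18.6+3.8a.
\end{equation}

If $r=5$ or $r=6$, take $b=1$ in \eqref{count} and use $x\ge0$ and \eqref{yb}. In both cases $56\delta\ge6.7+43a$. This contradicts the first bound in \eqref{up}.

If $r=7+j$ with $j\ge0$, take $b=\frac12$ and use \eqref{xb} and \eqref{yb}. We obtain
\[
56\delta\ge9.2+0.23j+(38.8+1.73j)a.
\]
Comparison with the two bounds in \eqref{up} yields
\[
\frac{5.2+0.23j}{4.4+2.6j}\le a\le\frac{9.4-0.23j}{35+1.73j}.
\]
This implies $0.99j^2-6.4j+140\le0$, which is impossible.
\end{proof}

\section{Monotonicity of a curvature ratio}\label{sec4}

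In this section $n\ge200$. We normalize $\hat Q=\frac n\kappa Q$ and $\hat P=\frac n\kappa P$ on Weyl tensors, and we also write $\hat P$ for the associated symmetric trilinear form. By Theorem \ref{cubic}, $|\hat P(Z)|\le|Z|^3$ for every Weyl tensor $Z$.

Let $N$ be a Weyl tensor with $|N|=1$, and let $h$ be a traceless symmetric matrix with $|h|=1$. Define
\begin{gather*}
U=\tfrac\kappa{n-2}U_h,\qquad t=\langle N,U\rangle,\qquad\beta=\hat P(N),\qquad d=\beta-t,\\
\xi=-\sqrt\Lambda\,\tr h^3,\qquad\varrho=\sqrt{1-t^2},\qquad\eta=\sqrt{1-t^2-\xi^2}.
\end{gather*}
To see that $\eta$ is real, put $\tau=\tr h^3$ and write
\[
h^2=\tfrac1ng+\tau h+q,\qquad U=tN+Z,
\]
so that $q\perp g,h$ and $Z\perp N$. Let $\chi=\sqrt\Lambda\,|q|$ and $\zeta=|Z|$. By \eqref{normU}, $|U|^2=1-\xi^2-\chi^2$. Hence
\[
\eta^2=\chi^2+\zeta^2.
\]
Thus $\eta$ measures both how far $h$ is from having two eigenvalues and how far $U$ is from the line through $N$. The next lemma says that $d$ is at most of second order in $\eta$.

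\begin{lemma}\label{second}
If $0<t<\beta$ and $\eta^2\le\varrho^2/2$, then
\[
t^3d\le(0.86+5.1\varrho+2.1\varrho^2)\,\eta^2.
\]
\end{lemma}

\begin{proof}
In an eigenbasis of $h$ one finds $Q(h\wedge h)=h\wedge h-2h^3\wedge h+h^2\wedge h^2$. The Ricci tensor of $h\wedge h$ is $-h^2$. So \eqref{ode} gives
\[
Q(U_h)=\big(h\wedge h-2h^3\wedge h+\tfrac{n-3}{n-2}h^2\wedge h^2\big)_W.
\]
Substituting the decomposition of $h^2$, we get $\hat Q(U)=(1-\xi^2)U+\Xi$, where
\[
\Xi=\frac{n\kappa}{(n-2)^2}\big(\tfrac{n-3}{n-2}\,q\wedge q-2m\wedge h\big)_W,\qquad m=hq+\tfrac\tau{n-2}q.
\]

We first estimate $\Xi$. Let $H=\max|h_i|$. Then $|\tau|\le H$ and $H^4\le\tr h^4\le\frac1n+\varrho^2$, so
\[
H^2\le0.071+\varrho.
\]
For traceless diagonal matrices $v,v'$, formula \eqref{Uh} gives
\[
U_h(v,v')=\langle h,v\rangle\langle h,v'\rangle-\frac n{n-2}\tr(h^2vv')+\frac{\langle v,v'\rangle}{(n-1)(n-2)}.
\]
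We also have
\begin{gather*}
\tr h^2q=|q|^2,\qquad\tr h^3q=\tau|q|^2+\tr hq^2,\\
\tr h^4q=\tfrac1n|q|^2+\tau\tr h^3q+\tr h^2q^2.
\end{gather*}
Using these identities and $\Lambda\le1.016$, we obtain
\begin{equation}\label{e1}
\begin{aligned}
\langle\Xi,U\rangle&=\Lambda\sum_iq_i^2\Big(-2+\tfrac2{n-2}-\tfrac1{(n-2)^2}+\Lambda(h_i^2+2\tau h_i+2\tau^2)\Big)\\
&\le\big(-2+\tfrac2{n-2}+2\Lambda H^2+3\xi^2\big)\chi^2\\
&\le(-1.84+2.04\varrho+3\varrho^2)\chi^2.
\end{aligned}
\end{equation}
Next, since $q\perp h$ and $\langle m,h\rangle=|q|^2$,
\begin{align*}
\big|\tfrac{n-3}{n-2}q\wedge q-2m\wedge h\big|^2&\le2\sum_{i,j}\big(\tfrac{n-3}{n-2}q_iq_j-m_ih_j-m_jh_i\big)^2\\
&\le4|m|^2+6|q|^4.
\end{align*}
Here $|m|\le\frac{n-1}{n-2}H|q|$ and $|q|^2\le\varrho^2/2$. So $|\Xi|^2\le(2.05H^2+1.52\varrho^2)\chi^2$, and Young's inequality gives
\begin{equation}\label{e2}
3|\Xi|\zeta\le1.7\chi^2+(0.2+2.72\varrho+2.02\varrho^2)\zeta^2.
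\end{equation}

We now bound the Hessian of $\hat P$ at $N$. Let $N'\perp N$ be a unit Weyl tensor and let $\epsilon>0$. Averaging the bounds for $\hat P(N\pm\epsilon N')$ gives
\[
\beta+3\epsilon^2\hat P(N,N',N')\le(1+\epsilon^2)^{3/2}\le1+\tfrac32\epsilon^2+\tfrac38\epsilon^4.
\]
Using $\beta>t$ and optimizing in $\epsilon$, we find $3\hat P(N,N',N')\le\frac32+\sqrt{\frac32(1-t)}$. Since $t^2(1-t)\le\varrho^2/2$ and $\zeta^2\le\varrho^2/2$, it follows that
\begin{equation}\label{e3}
3t\hat P(N,Z,Z)+2\hat P(Z)\le\big(\tfrac32t+2.29\varrho\big)\zeta^2.
\end{equation}

Finally, expand $t^3\beta=\hat P(U-Z)$ and use $1-\xi^2=t^2+\eta^2$:
\begin{align*}
t^3d&=\langle\hat Q(U),U-3Z\rangle+3t\hat P(N,Z,Z)+2\hat P(Z)-t^4\\
&\le t^2(\chi^2-\zeta^2)+\langle\Xi,U\rangle+3|\Xi|\zeta+3t\hat P(N,Z,Z)+2\hat P(Z).
\end{align*}
By \eqref{e1}--\eqref{e3} and $\frac32t-t^2\le\frac9{16}$, this is at most
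\[
(0.86+2.04\varrho+2\varrho^2)\chi^2+(0.77+5.01\varrho+2.02\varrho^2)\zeta^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
Let $u=(\R^2-\kappa^2|W|^2)^{1/2}$. We must show that
\begin{equation}\label{key}
\Rm(\Ric,\Ric)\le|\Ric|^2\,\dot u/u.
\end{equation}
By \eqref{ode} and the decomposition of the curvature tensor,
\begin{align*}
u\dot u&=\R|\Ric|^2-\kappa^2P(W)-(n-1)W(E,E),\\
\Rm(\Ric,\Ric)&=\frac{\R^3}{n^2}+\frac{2n-3}{n(n-1)}\R|E|^2+W(E,E)-\frac2{n-2}\tr E^3.
\end{align*}
Scale so that $\R=n$. Write $W=\frac{nw}\kappa N$ and $E=\sqrt{ne}\,h$, with $0\le w<1$, $e\ge0$, and $N,h$ as above. Then $W(E,E)=\frac{n^2}{n-1}wte$. With $\nu=(n-1)^{-1/2}$, inequality \eqref{key} becomes $D\ge0$, where
\begin{align*}
D={}&(1+e)(1+e-w^3\beta-wte)\\
&-(1-w^2)\big(1+(2-\nu^2)e+(1+\nu^2)wte+2\nu\xi e^{3/2}\big).
\end{align*}
If $e=0$, then $D=w^2(1-w\beta)\ge0$. If $e>0$, put
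\[
\ell=2(t-w)+w^2d,\qquad\xi_0=\frac{\nu(1-wt)}{\sqrt e},\qquad\Gamma=\eta^2+(\xi-\xi_0)^2.
\]
Using $(t-w)^2+(1-w^2)(1-t^2)=(1-wt)^2$, one checks the identity
\begin{equation}\label{ident}
D=w^2(1-w\beta)-we\ell+\frac{e^2}{1-wt}\big((t-w)^2+(1-w^2)\Gamma\big).
\end{equation}

Suppose that $D<0$. Then \eqref{ident} gives $w>0$ and $e\ell>w(1-w\beta)\ge w(1-w)$. By the arithmetic--geometric mean inequality, it also gives
\begin{equation}\label{disc}
(1-w\beta)\big((t-w)^2+(1-w^2)\Gamma\big)<\tfrac14\ell^2(1-wt).
\end{equation}
If $d\le0$, then $0<\ell\le2(t-w)$ and $1-w\beta\ge1-wt$, which contradicts \eqref{disc}. So $0<d\le1-t$. Consequently
\[
0<\ell\le2(t-w)+w^2(1-t)\le2t(1-w).
\]
In particular $t>w(2-w)/(2-w^2)$, and we deduce
\begin{equation}\label{facts}
t>\frac w2,\qquad1-wt\le2(1-w^2),\qquad e>\frac w{2t}.
\end{equation}
Expanding \eqref{disc} and using \eqref{facts}, we get
\begin{align*}
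(1-w\beta)(1-w^2)\Gamma&<wd\Big(t(t-w)(1-w^2)+\tfrac14(1-wt)w^3d\Big)\\
&\le wd\,t(1-w^2)(t-w+wd)\\
&\le wd\,t^2(1-w^2)(1-w).
\end{align*}
Therefore
\begin{equation}\label{Gam}
\eta^2\le\Gamma<wt^2d\le\tfrac12wt\varrho^2.
\end{equation}
So Lemma \ref{second} applies. Together with $\eta^2<wt^2d$, it yields
\begin{equation}\label{upper}
t/w<0.86+5.1\varrho+2.1\varrho^2.
\end{equation}

On the other hand, $\sqrt\Gamma$ is the distance from $(\xi_0,0)$ to the point $(\xi,\eta)$, whose length is $\varrho$. Put $v=(wt)^{-1/2}>1$, so that $tv=\sqrt{t/w}$. By \eqref{Gam} and \eqref{facts},
\[
\varrho\Big(1-\frac1{\sqrt2\,v}\Big)<\xi_0<\sqrt2\,\nu t\,\frac{v^2-1}v.
\]
The quadratic $(v-0.93)(v-1/\sqrt2)-0.3(v^2-1)$ has negative discriminant, so it is positive. Hence $0.3\varrho<\sqrt2\,\nu t(v-0.93)$. Since $n\ge200$, this gives $tv>0.93t+2.99\varrho$. Squaring, and using $t^2=1-\varrho^2$ and $t\ge1-\varrho$, we obtain
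\[
t/w>0.864+5.5\varrho+2.5\varrho^2.
\]
This contradicts \eqref{upper}.
\end{proof}

\section{Gap results for Weyl tensor}\label{sec5}

We begin with the case of strict inequality in \eqref{cone}. We do not assume completeness here, so that the result also applies to tangent flows.

\begin{proposition}\label{local}
Let $(M,g,f)$ be a shrinker of dimension $n\ge200$ with $\kappa|W|<\R$. Suppose that there are compactly supported Lipschitz functions $\phi_j$, equal to $1$ on any given compact set for large $j$, such that
\[
\int_M|\nabla\phi_j|^2|\Ric|^2e^{-f}dv\to0.
\]
Then $M$ is locally isometric to $S^k\times\mathbb R^{n-k}$ with $k>n/2$.
\end{proposition}

\begin{proof}
The function $u=(\R^2-\kappa^2|W|^2)^{1/2}$ is concave and homogeneous of degree one in $\Rm$. So \eqref{pde} gives $\Delta_fu\le u-2\dot u$. Put $\mathcal E=\Ric/u$ and $F=f-2\ln u$. By \eqref{pde} and \eqref{key},
\begin{align*}
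\langle\Delta_F\mathcal E,\mathcal E\rangle&=\frac{\langle\Delta_f\Ric,\Ric\rangle}{u^2}-\frac{|\Ric|^2\Delta_fu}{u^3}\\
&\ge\frac2{u^2}\Big(|\Ric|^2\frac{\dot u}u-\Rm(\Ric,\Ric)\Big)\ge0.
\end{align*}
Multiplying by $\phi_j^2e^{-F}$ and integrating by parts, we find
\[
\int_M\phi_j^2|\nabla\mathcal E|^2e^{-F}dv\le4\int_M|\nabla\phi_j|^2|\Ric|^2e^{-f}dv\to0.
\]
So $\mathcal E$ is parallel. Hence $\R/u$ is constant and $\Ric/\R$ is parallel.

Thus $M$ is locally a product whose factors have Ricci tensors $\lambda_i\R\,g_i$, with distinct constants $\lambda_i$. The function $\lambda_i\R$ depends only on the $i$-th factor. If two of the $\lambda_i$ are nonzero, then $\R$ is constant. Suppose that only one is nonzero, on a factor of dimension $k$. Then $W$ is the orthogonal sum of the Weyl tensors of the factors and the Weyl tensor of a cylinder $S^k\times\mathbb R^{n-k}$ with scalar curvature $\R$. By \eqref{cyl}, $k>n/2$. So $\R$ is again constant, by Schur's lemma.

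It follows that $\Ric$ is parallel, and \eqref{pde} gives $\Ric=2\Ric^2$. Locally, then, $M=M_1^k\times M_2^{n-k}$ with $k>n/2$, where $M_1$ is Einstein with constant $\frac12$ and $M_2$ is Ricci-flat. Since $u$ is constant, the Weyl tensors $W_1$ and $W_2$ of the factors have constant norms.

On $M_2$ we have $\mathrm{Hess}\,f=\frac12g$. So the flow of $\nabla f$ consists of nontrivial homotheties, and the constant $|W_2|$ must vanish. On $M_1$, the Bochner formula and Theorem \ref{cubic} give
\[
0\ge|W_1|^2-2P(W_1)\ge|W_1|^2\big(1-\tfrac{2\kappa}n|W_1|\big).
\]
Since $\kappa|W_1|<\R\le n/2$, we conclude that $W_1=0$.
\end{proof}

Next we record a differential inequality. By \eqref{ode} and \eqref{pde},
\[
\tfrac12\Delta_f|W|^2=|\nabla W|^2+|W|^2-2P(W)-\tfrac4{n-2}W(E,E).
\]
By \eqref{normU}, $W(E,E)\le\frac{n-2}{2\kappa}|W||E|^2$. Where $W\ne0$, Kato's inequality and Theorem \ref{cubic} therefore give
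\[
\Delta_f(\kappa|W|)\ge\kappa|W|-\tfrac2n\kappa^2|W|^2-2|E|^2.
\]
On the other hand, $\Delta_f\R=\R-\frac2n\R^2-2|E|^2$. So the function $\psi=\kappa|W|-\R$ satisfies
\begin{equation}\label{psi}
\Delta_f\psi\ge\psi-\tfrac2n(\kappa|W|+\R)\psi\qquad\text{where }W\ne0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $M$ is simply connected and that $\R>0$. Then $\psi\le0$, and $W\ne0$ near each zero of $\psi$. By \eqref{psi} and the strong maximum principle, either $\psi<0$ or $\psi\equiv0$.

Suppose that $\psi<0$. Munteanu and Sesum \cite{MS} proved that $\int_M|\Ric|^2e^{-f}dv<\infty$ on every complete shrinker. So Proposition \ref{local} applies with the usual distance cutoffs, and $M=S^k\times\mathbb R^{n-k}$ with $k>n/2$.

Suppose that $\psi\equiv0$. Then equality holds in Kato's inequality, so $W/|W|$ is parallel. Equality also holds in Theorem \ref{cubic}, so $W$ is a multiple of $U_h$ with $h^2=g/n$. The line through $h$ is the top eigenspace of $W$ on symmetric tensors, so it is parallel. By de Rham's theorem, $M$ is a product of two complete manifolds of dimension $n/2$, and each of them is a shrinker.

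The mixed sectional curvatures of $M$ vanish, and at each point those of $W$ are all equal. Hence the Schouten tensor is a multiple of the metric on each factor. By \eqref{Uh} and Schur's lemma, each factor has constant curvature. So $M$ is $S^{n/2}\times S^{n/2}$ or $S^{n/2}\times\mathbb R^{n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intgap}]
Let $\psi_+=\max\{\psi,0\}$. Where $\psi>0$, inequality \eqref{psi} gives $\Delta_f\psi\ge\psi-\frac{4\kappa}n|W|\psi$. Take a cutoff function $\phi$ and put $\varphi=\phi\psi_+e^{-f/2}$. Integration by parts gives
\begin{align*}
I&:=\int_M\big(|\nabla(\phi\psi_+)|^2+\phi^2\psi_+^2\big)e^{-f}dv\\
&\le\frac{4\kappa}n\int_M|W|\varphi^2dv+\int_M|\nabla\phi|^2\psi_+^2e^{-f}dv.
\end{align*}
Since $|\nabla f|^2-2\Delta f=\R+f-n$, we have
\[
4\int_M|\nabla(\phi\psi_+)|^2e^{-f}dv=\int_M\big(4|\nabla\varphi|^2+(\R+f-n)\varphi^2\big)dv.
\]
As $f\ge0$, it follows that $nI\ge\int_M(4|\nabla\varphi|^2+\R\varphi^2)dv$. By \eqref{sob} and H\"older's inequality,
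\[
\Big(\frac{e^{2\mu/n}}{C(n)}-4\kappa\|W\|_{n/2}\Big)\|\varphi\|^2_{2n/(n-2)}\le n\int_M|\nabla\phi|^2\psi_+^2e^{-f}dv.
\]
The integral $\int_M\psi_+^2e^{-f}dv$ is finite, because $\psi_+\le\kappa|W|\in L^{n/2}$. Letting $\phi$ exhaust $M$, we get $\psi_+\equiv0$. So $M$ is one of the spaces in Theorem \ref{main}.

For $k\le n-2$, a finite quotient of $S^k\times\mathbb R^{n-k}$ has infinite volume and constant $|W|>0$, so it is excluded. On a quotient of $S^{n/2}\times S^{n/2}$, taking $\varphi=1$ in \eqref{sob} gives
\[
\kappa\|W\|_{n/2}=\|\R\|_{n/2}\ge e^{2\mu/n}/C(n).
\]
So this case is excluded too.
\end{proof}

For Einstein manifolds, Theorem \ref{cubic} also gives the optimal constant, for even $n\ge88$, in the integral gap theorem of \cite[Proposition 5.2]{Wu}.

\begin{proposition}
Let $(M,g)$ be a closed Einstein manifold of dimension $n\ge88$ with $\R>0$. If $\kappa\|W\|_{n/2}\le\R\,\mathrm{Vol}(M)^{2/n}$, then $M$ is a finite quotient of a round $S^n$ or of $S^{n/2}\times S^{n/2}$.
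\end{proposition}

\begin{proof}
The Bochner formula and Theorem \ref{cubic} give
\[
\int_M\big(\tfrac n2|\nabla W|^2+\R|W|^2\big)dv=n\int_MP(W)dv\le\kappa\|W\|_{n/2}\|W\|^2_{2n/(n-2)}.
\]
By the hypothesis and the Sobolev inequality of Ilias \cite{Il}, the right side is at most
\[
\int_M\big(\tfrac{4(n-1)}{n-2}|\nabla|W||^2+\R|W|^2\big)dv.
\]
So $\nabla W=0$ and equality holds in Theorem \ref{cubic}. If $W\ne0$, we conclude as in the proof of Theorem \ref{main}.
\end{proof}

\section{Singularities of the Ricci flow}\label{sec6}

\begin{proof}[Proof of Theorem \ref{flow}]
(I) For $K>0$, consider the set of curvature tensors satisfying
\[
\kappa|W|\le\R,\qquad|\Ric|\le K(\R^2-\kappa^2|W|^2)^{1/2}.
\]
It is a closed convex $O(n)$-invariant cone, and its nonzero elements satisfy $\kappa|W|<\R$. By Theorem \ref{mono} it is preserved by Hamilton's ODE. By Hamilton's maximum principle \cite{Ha}, it is preserved by the Ricci flow. For large $K$ it contains the curvature of $g(0)$. Since $\R^2\le n|\Ric|^2$, we get
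\[
\kappa^2|W|^2\le\Big(1-\frac1{nK^2}\Big)\R^2,\qquad|\Ric|\le K\R
\]
for all $t$. This proves (I). These bounds are scale invariant, so they pass to smooth limits.

(II) By Enders, M\"uller and Topping \cite{EMT}, the parabolic rescalings of a Type I flow at a singular point subconverge smoothly to a complete nonflat shrinker. By (I) it satisfies $\kappa|W|<\R$. The claim follows from Theorem \ref{main}.

(III) We use the following properties of a tangent flow at time $T$. By \cite{Ba}, it is a shrinking soliton on a singular space. Its regular part is a connected smooth shrinker, on which the convergence is smooth. Its singular set has Minkowski dimension at most $n-4$. By \cite{CMZ}, the potential grows quadratically and the volume grows at most polynomially.

Normalize $f$ so that $\R+|\nabla f|^2=f$. By (I), $|\Rm|\le C\R\le Cf$ on the regular part. The strong maximum principle shows that either $\R\equiv0$ or $\R>0$ there. In the first case the regular part is flat.

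In the second case $\kappa|W|<\R$. Moreover, $|\Ric|^2e^{-f}$ is bounded and integrable. Take the product of a cutoff at a large distance and a cutoff at a small distance $\varepsilon$ from the singular set. On a bounded set, the Dirichlet energy of the second cutoff tends to zero with $\varepsilon$, because the singular set has codimension greater than two. So such products satisfy the hypothesis of Proposition \ref{local}, and (III) follows.
\end{proof}

\end{document}
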